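\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,tcolorbox,enumitem,hyperref}
\tcbset{colframe=black,colback=white,boxrule=0.5pt,arc=2mm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\title{Exponential Lower Bounds for Approximate Cut Sparsifiers\\ and Capacitated Sensitivity Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a unit-capacity graph with $\sigma$ susceptible edges, $O(\sigma^2)$ words suffice to report the maximum flow after updates to those edges. With capacities, exact answers need exponential space. Whether $(1+\eps)$-approximate answers need only polynomial space is the data-structure form of a basic question in vertex sparsification: does every graph with $k$ terminals have a $(1+\eps)$ cut sparsifier of size $\poly(k/\eps)$?

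We answer both questions negatively. For $k\ge1/\eps$, any data structure that $(1+\eps)$-approximates the terminal minimum cuts of an undirected graph needs $k\cdot2^{\Omega(1/\eps)}$ bits. Cut and flow sparsifiers, with arbitrary Steiner vertices, need $2^{\Omega(1/\eps)}$ vertices. There are also sparse $n$-vertex graphs with $O(\log n)$ terminals that need $n^{0.99}$ bits at error $1/\mathrm{polylog}(n)$. For directed graphs the bound grows to $(\eps k)^{\Omega(1/\eps)}$. All bounds are unconditional and follow from a reduction from catalytic branching programs to minimum cuts.

We complement them with a sketch of $k\log k\cdot(1/\eps)^{O(1/\eps)}$ bits whose error is $\eps$ times the total capacity. For this additive guarantee, the exponent is tight up to a factor $\log(1/\eps)$.
\end{abstract}

\section{Introduction}

A large network is often queried many times while only a few of its links change. A \emph{sensitivity oracle} summarizes the network once and then answers each query from the summary. Choudhary, Kumar and Saggi~\cite{CKS26} recently gave such oracles for flows, cuts, matchings and matroid problems under any number $f$ of updates. In their \emph{subset sensitivity model}, updates are confined to $\sigma$ edges announced in advance. Their oracle for $(s,t)$-max-flow takes $O(\sigma^2)$ words, whatever the size of the graph.

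That oracle is for unit capacities. When links have capacities, a single failure can remove many units of flow, and the problem becomes one of \emph{vertex sparsification}. Call $s$, $t$ and the endpoints of the susceptible edges \emph{terminals}. The answer to every query is determined by the minimum cuts, in the rest of the graph, between the two sides of each bipartition of the terminals. For $k$ terminals, the following is known about storing these cuts.
\begin{itemize}[leftmargin=2em,itemsep=1pt]
\item Exact values need $2^{\Omega(k)}$ space~\cite{KR13,KhR14,AKLT15}.
\item A graph on the terminals alone preserves them within a factor $O(\log k/\log\log k)$ in the undirected case~\cite{Moi09,LM10,EGK14}.
\item A factor $1+\eps$ is achievable with size $\poly(k/\eps)$ in undirected quasi-bipartite graphs~\cite{AGK14,JLLS23} and planar graphs~\cite{CT25}.
\item Strong lower bounds for factor $1+\eps$ are known when the sparsifier must be obtained by contracting vertices~\cite{CT24,CT25}. They do not extend to other sparsifiers: the bound of~\cite{CT25} holds for quasi-bipartite graphs, where other methods achieve $\widetilde O(k/\eps^2)$.
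\end{itemize}
Thus approximation removes the exponential barrier in important special cases. This leaves the following question, which goes back to the work of Andoni, Gupta and Krauthgamer~\cite{AGK14}.

\begin{tcolorbox}
\emph{Can the terminal minimum cuts of every capacitated graph be preserved within a factor $1+\eps$ by a graph, or by any data structure, of size $\poly(k/\eps)$?}
\end{tcolorbox}

We show that they cannot. We know of no earlier lower bound, for unrestricted sparsifiers or data structures, that is superpolynomial in $k/\eps$.

\subsection{Our Contributions}

Table~\ref{tab:main} lists our bounds. The space lower bounds allow randomization, unlimited query time, and failure probability $1/3$ on each query.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Object} & \textbf{Regime} & \textbf{Size} & \textbf{Ref.}\\
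\midrule
\multicolumn{4}{@{}l}{\emph{Lower bounds, undirected graphs}}\\
Cut sketch & $k\ge1/\eps$ & $\Omega(\eps k\,2^{1/(4\eps)})$ bits & Thm~\ref{thm:main}\\
Cut or flow sparsifier & $k\le 1/\eps$ & $\Omega(\eps\,2^{1/(8\eps)})$ edges & Thm~\ref{thm:sparsifier}\\
Cut sketch & $\eps=1/k^2$ & $\Omega(2^k/\sqrt k)$ bits & Thm~\ref{thm:table}\\
Sketch or sparsifier & $k=O(\log n)$, $\eps=\log^{-O(1)}n$ & $n^{1-\gamma}$ bits or edges & Thm~\ref{thm:small}\\
Max-flow oracle & $\eps<1/(2f)$ & $\Omega(2^{f/2})$ bits & Thm~\ref{thm:oracle}\\
\multicolumn{4}{@{}l}{\emph{Lower bounds, directed graphs}}\\
Cut sketch & $k\ge2/\eps$ & $\Omega((\eps k)^{1/(4\eps)-1})$ bits & Thm~\ref{thm:directed}\\
Max-flow oracle & $\eps<1/(2f)$ & $\Omega(\lfloor\sigma/f\rfloor^{f/2})$ bits & Thm~\ref{thm:oracle}\\
\multicolumn{4}{@{}l}{\emph{Upper bound, all graphs}}\\
Cut sketch & error $\eps\cdot$(total capacity) & $k\log k\,(1/\eps)^{O(1/\eps)}$ bits & Thm~\ref{thm:upper}\\
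\bottomrule
\end{tabular}
\caption{Size of approximate representations of terminal cuts. Here $\gamma>0$ is any constant.}
\label{tab:main}
\end{table}

\paragraph{Undirected graphs.}
Our main result is that the size must be exponential in $1/\eps$. In particular, error $\Theta(1/k)$ already requires size $2^{\Omega(k)}$. At error $1/k^2$, the table of all $2^{k-1}$ cut values is optimal up to a factor polynomial in $k$.

\paragraph{Dependence on the size of the graph.}
The graphs behind the main bound are very large, so that bound alone leaves room for size $\poly(k,1/\eps,\log n)$. Theorem~\ref{thm:small} excludes this, and even size $\poly(k/\eps)\cdot n^{1-\gamma}$ for any fixed $\gamma>0$.

\paragraph{Directed graphs.}
Here the exponent of $k$ itself must grow with $1/\eps$. No bound of the form $g(\eps)\cdot\poly(k)$ is possible, for any function $g$.

\paragraph{Subset sensitivity.}
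The polynomial space bound of~\cite{CKS26} does not extend to capacitated graphs, even with approximation. It fails already when the susceptible edges are the only edges of capacity greater than one. For directed graphs, our bound is roughly the square root of the number of possible queries.

\paragraph{Tightness, and what remains open.}
Each hard query in our main construction cuts at least a quarter of all edges. Theorem~\ref{thm:upper} shows that, for such queries, our exponent cannot be improved by more than a factor $O(\log(1/\eps))$. We do not prove a matching upper bound for multiplicative error on all queries. In particular, we leave open whether undirected graphs have sketches of size polynomial in $k$ for each \emph{fixed} $\eps$.

\subsection{Technical Overview}

We want to store an arbitrary function $F:\{0,1\}^h\to\{0,1\}$ in a graph with $O(h)$ terminals. Each input $x$ will name a bipartition of the terminals, and its minimum cut should reveal $F(x)$ through a relative change of order $1/h$.

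\paragraph{Terminals as switches.}
Suppose that terminals $p$ and $\bar p$ always lie on opposite sides. We give a gadget with eight edges that acts as an edge $uv$ when $p$ is on the source side, and as no edge otherwise. In both cases it adds the same constant to the cut. Terminal cuts can therefore simulate a network whose edges are switched on and off by the bits of $x$. The price is an additive overhead proportional to the number of switches.

\paragraph{The obstacle.}
A decision tree for $F$ is such a network, but it has about $2^h$ switches and carries one unit of flow. The relative change is then $2^{-h}$, which no useful approximation detects. We need a network in which a constant fraction of the switches carries useful flow on \emph{every} input.

\paragraph{Computing many copies at once.}
Potechin~\cite{Pot17} showed that branching programs can compute enough copies of any function with only $O(h)$ nodes per copy. We use the following short version of his construction. Create one lane for each function $g:\F_2^h\to\F_2$. Translate the argument of $g$ by $x$, one bit at a time. Then add $F$ to the resulting function, and translate back. Each step permutes the lanes, so no lane is ever idle. The net effect is
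\[
g(y)\ \longmapsto\ g(y)+F(y+x).
\]
Hence the bit $g(0)$ flips in every lane if $F(x)=1$, and in no lane otherwise. We attach both ends of each lane to the source or the sink according to this bit. There are only $2h$ layers of switches, so $F(x)$ changes the minimum cut by a factor $1+1/(4h)$.

\paragraph{Smaller graphs and larger alphabets.}
The interpolation method of Cook and Mertz~\cite{CM24} reduces the number of lanes to $2^{(1+\gamma)h}$, at the cost of $\poly(h)$ layers. In directed graphs we design a switch that costs nothing when it is off. A layer can then read a variable with many values at the same price as one bit.

\paragraph{The upper bound.}
We run $O(1/\eps)$ steps of accelerated stochastic gradient descent on the fractional cut problem. The final value at a vertex depends on a small random tree around it, and this tree does not depend on the query. The sketch stores a sample of these trees.

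\subsection{Related Works}

\noindent\emph{Sensitivity Oracles.}
Van den Brand and Saranurak~\cite{BS19} handle reachability and distances under many updates by algebraic methods, which~\cite{CKS26} extends to flows and matroids. For capacitated graphs, Baswana and Bhanja~\cite{BB24} give compact $(s,t)$-min-cut oracles for a single edge update. Assadi, Khanna, Li and Tannen~\cite{AKLT15} introduced dynamic sketching, a close relative of the subset model, and related its max-flow problem to cut sketches.

\medskip\noindent\emph{Vertex Sparsifiers.}
Hagerup, Katajainen, Nishimura and Ragde~\cite{HKNR98} constructed exact cut sparsifiers with $2^{2^k}$ vertices. For integer capacities, there are sparsifiers whose size is polynomial in the total capacity at the terminals~\cite{Chu12,KW20}. This is consistent with our results, since our terminals have very high degree.

\medskip\noindent\emph{Catalytic Computation.}
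Catalytic branching programs were defined by Girard, Kouck\'y and McKenzie~\cite{GKM15}. The programs in Section~\ref{sec:programs} are adaptations of those of Potechin~\cite{Pot17} and Cook and Mertz~\cite{CM22,CM24}; we include full proofs but claim no novelty for them. Our contribution to the lower bounds is their simulation by terminal cuts.

\medskip\noindent\emph{Local Algorithms.}
Estimating an optimum by simulating a local algorithm at sampled places is due to Parnas and Ron~\cite{PR07}. Our upper bound combines this idea with Nesterov's smoothing~\cite{Nes05} and Lan's stochastic method~\cite{Lan12}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes definitions, and Section~\ref{sec:programs} constructs the programs. Sections~\ref{sec:undirected} and~\ref{sec:directed} prove the lower bounds for undirected and directed graphs. Section~\ref{sec:oracles} transfers them to sensitivity oracles. Section~\ref{sec:upper} gives the upper bound.

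\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E,c)$ be a graph with nonnegative capacities and a set $T\subseteq V$ of $k$ terminals. Parallel edges are allowed. We write a cut as a map $\phi:V\to\{0,1\}$, where $1$ denotes the source side. An undirected edge $uv$ contributes $c(uv)\,|\phi(u)-\phi(v)|$ to its value. An arc $(u,v)$ contributes $c(u,v)\,\phi(u)(1-\phi(v))$. For $X\subseteq T$, let $\mc_G(X)$ be the minimum value of a cut that equals $1$ on $X$ and $0$ on $T\setminus X$. Logarithms have base two.

\begin{definition}[Sketches and sparsifiers]
A \emph{$(1+\eps)$-sketch} is a possibly random bit string computed from $(G,T)$. For each fixed $X$, a decoder that sees only this string and $X$ must output, with probability at least $2/3$, a number in $[\mc_G(X),(1+\eps)\mc_G(X)]$.

A \emph{$(1+\eps)$ cut sparsifier} is any graph $H$ containing $T$, with nonnegative real capacities, such that $\mc_G(X)\le\mc_H(X)\le(1+\eps)\mc_G(X)$ for all $X\subseteq T$.
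\end{definition}

For an undirected graph, let $\mathcal D(G)$ be the set of demands between terminal pairs that can be routed simultaneously. A \emph{$(1+\eps)$ flow sparsifier} $H$ satisfies $\mathcal D(G)\subseteq\mathcal D(H)\subseteq(1+\eps)\mathcal D(G)$. By the max-flow min-cut theorem and path decomposition, $\mc_G(X)$ is the largest total demand between $X$ and $T\setminus X$ in a member of $\mathcal D(G)$. Hence every flow sparsifier is a cut sparsifier of the same quality.

\paragraph{Hard families.}
All our multiplicative lower bounds use the following template.

\begin{definition}
Let $I$ be a finite set and $0<\delta\le1$. A \emph{$\delta$-hard family on $I$} consists of graphs $G_F$, one for each $F:I\to\{0,1\}$, with a common terminal set $T$. It comes with sets $X_x\subseteq T$ for $x\in I$ and a number $\Lambda>0$, all independent of $F$, such that
\[
\mc_{G_F}(X_x)=\Lambda\,\bigl(1+\delta F(x)\bigr)\qquad\text{for all $F$ and $x$.}
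\]
\end{definition}

\begin{lemma}\label{lem:hard}
Consider a $\delta$-hard family on $I$ with $k$ terminals.
\begin{enumerate}[label=(\alph*)]
\item If $\eps<\delta$, then $(1+\eps)$-sketches for this family need $\Omega(|I|)$ bits.
\item If $\eps\le\delta/2$ and every $G_F$ has a $(1+\eps)$ cut sparsifier with at most $M$ edges, then $M\log(Mk/\delta)=\Omega(|I|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A correct estimate for $X_x$ is at least $\Lambda(1+\delta)$ exactly when $F(x)=1$. So each bit $F(x)$ can be recovered with probability at least $2/3$. Choose $F$ uniformly at random. By Fano's inequality, the sketch carries at least $1-H_2(1/3)>0$ bits of information about each $F(x)$, where $H_2$ is the binary entropy. The bits $F(x)$ are independent, so the sketch has entropy at least $(1-H_2(1/3))|I|$. The same argument applies conditionally on any shared randomness.

(b) In the sparsifier of $G_F$, the value of $X_x$ is at most $\Lambda(1+\delta/2)$ if $F(x)=0$, and at least $\Lambda(1+\delta)$ if $F(x)=1$. Both statements remain true after capping all capacities at $2\Lambda$. Next round each capacity down to a multiple of $\delta\Lambda/(4M)$. Every cut loses at most $\delta\Lambda/4$, so the rounded graph still determines $F$.

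Each rounded capacity takes one of at most $8M/\delta+1$ values, and at most $2M$ non-terminals are incident to edges. There are therefore $2^{O(M\log(Mk/\delta))}$ rounded graphs, ignoring isolated non-terminals. They must distinguish $2^{|I|}$ functions.
\end{proof}

\paragraph{Stochastic optimization.}
The following result is used only in Section~\ref{sec:upper}.

\begin{lemma}[\cite{Lan12}]\label{lem:lan}
Let $K$ be a compact convex set of diameter at most $D$ in a Euclidean space. Let $\Psi$ be convex with $\beta$-Lipschitz gradient. Suppose that at any point $w$ we can draw a fresh unbiased estimate $\hat g(w)$ of $\nabla\Psi(w)$, with mean squared error at most $\nu^2$. For every $R\ge1$ there are numbers $\alpha_j\in(0,1]$ and $\eta_j>0$, depending only on $D,\beta,\nu,R$, such that the iteration
\[
w_j=\alpha_jy_{j-1}+(1-\alpha_j)\bar y_{j-1},\qquad
y_j=\mathrm{proj}_K\bigl(y_{j-1}-\eta_j\hat g(w_j)\bigr),\qquad
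\bar y_j=\alpha_jy_j+(1-\alpha_j)\bar y_{j-1},
\]
started at $y_0=\bar y_0\in K$, satisfies $\mathbb E\,\Psi(\bar y_R)-\min_K\Psi=O(\beta D^2/R^2+\nu D/\sqrt R)$.
\end{lemma}

\section{Permutation Programs}\label{sec:programs}

Throughout, $q\ge2$ and the input is $x=(x_1,\dots,x_h)\in\Z_q^h$.

\begin{definition}
A \emph{program} of length $L\ge1$ has a finite state set $\Sigma$, a labeling $\lab:\Sigma\to\F_2$, and $L$ instructions. Instruction $j$ consists of an index $i_j\in[h]$ and a permutation $\pi_{j,v}$ of $\Sigma$ for each $v\in\Z_q$. On input $x$, the program applies
\[
\Pi_x=\pi_{L,x_{i_L}}\circ\dots\circ\pi_{1,x_{i_1}}.
\]
It \emph{computes} $F:\Z_q^h\to\F_2$ if $\lab(\Pi_x(z))=\lab(z)+F(x)$ for every input $x$ and every state $z$.
\end{definition}

A permutation that does not depend on $x$ can be absorbed into a neighboring instruction. Such \emph{static} steps do not count toward the length. In each construction below, $L$ and $\Sigma$ do not depend on $F$.

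\begin{lemma}[after \cite{Pot17}]\label{lem:short}
Every $F:\Z_q^h\to\F_2$ is computed by a program with $L=2h$ and $|\Sigma|=2^{q^h}$.
\end{lemma}

\begin{proof}
The states are all functions $g:\Z_q^h\to\F_2$, and $\lab(g)=g(0)$. Let $e_i$ be the $i$-th unit vector. For $i=1,\dots,h$, one instruction replaces $g$ by $y\mapsto g(y-x_ie_i)$. A static step then adds $F$ to the state. Finally, for $i=1,\dots,h$, one instruction replaces $g$ by $y\mapsto g(y+x_ie_i)$. Each step is a permutation of the states.

Over the three phases, an initial state $g$ becomes $g(y-x)$, then $g(y-x)+F(y)$, then $g(y)+F(y+x)$. The final label is $g(0)+F(x)$.
\end{proof}

The next construction is longer but has far fewer states.

\begin{lemma}[after \cite{CM24}]\label{lem:poly}
Let $\F$ be a finite field of characteristic two, and let $P:\F^m\to\F$ be a polynomial of total degree at most $d\le|\F|-2$. Suppose that there are maps $E_i:\Z_q\to\F^m$ with $F(x)=P\bigl(\sum_iE_i(x_i)\bigr)$ for all $x$. Then $F$ is computed by a program with $L=2h(d+1)$ and $|\Sigma|=2|\F|^m$.
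\end{lemma}

\begin{proof}
Write $y=\sum_iE_i(x_i)$. Fix distinct nonzero $\theta_0,\dots,\theta_d\in\F$. By interpolation, there are $\kappa_0,\dots,\kappa_d\in\F$ such that $p(0)=\sum_j\kappa_jp(\theta_j)$ for every univariate polynomial $p$ of degree at most $d$. Taking $p(\theta)=P(y+\theta r)$ gives
\begin{equation}\label{eq:interp}
F(x)=\sum_{j=0}^d\kappa_jP(y+\theta_jr)\qquad\text{for every }r\in\F^m.
\end{equation}
Fix an $\F_2$-linear map $\tau:\F\to\F_2$ with $\tau(1)=1$. The states are pairs $(r,b)\in\F^m\times\F_2$, with label $b$. For $j=0,\dots,d$, the program performs these steps:
\begin{enumerate}[itemsep=0pt]
\item multiply $r$ by $\theta_j$ (static);
\item add $y$ to $r$ ($h$ instructions);
\item add $\tau(\kappa_jP(r))$ to $b$ (static);
\item subtract $y$ from $r$ ($h$ instructions);
\item divide $r$ by $\theta_j$ (static).
\end{enumerate}
All steps are permutations. Round $j$ restores $r$ and adds $\tau(\kappa_jP(y+\theta_jr))$ to $b$. By~\eqref{eq:interp}, the total added to $b$ is $F(x)$.
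\end{proof}

\begin{corollary}\label{cor:small}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Fix an integer $c\ge1$. For infinitely many $h$, every $F:\Z_2^h\to\F_2$ is computed by a program with $L\le2h^{c+2}$ and $|\Sigma|=2^{(1+1/c)h+1}$.
\item For all $q$ and $h$, every $F:\Z_q^h\to\F_2$ is computed by a program with $L=2h(h+1)$ and $|\Sigma|\le2(2h+4)^{qh}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) For $\mu\ge1$, let $m=2^\mu$ and $h=c\mu m$, and let $\F$ have size $2^{(c+1)\mu}=m^{c+1}$. Choose an $\F_2$-subspace $S\subseteq\F$ of dimension $c\mu$, so $|S|=m^c$. A basis of $S^m$ identifies $\Z_2^h$ with $S^m$ by a map of the form $x\mapsto\sum_iE_i(x_i)$. Interpolate $F$ on $S^m$ by a polynomial of degree less than $m^c$ in each variable. Its total degree is at most $d=m^{c+1}-m\le|\F|-2$. Lemma~\ref{lem:poly} gives $L\le2hm^{c+1}\le2h^{c+2}$ and $|\Sigma|=2\cdot2^{(c+1)\mu m}$.

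(b) Take $\F$ with $h+2\le|\F|<2h+4$. Use $m=qh$ coordinates $u_{i,v}$, and let $E_i(v)$ be the unit vector of coordinate $(i,v)$. Apply Lemma~\ref{lem:poly} with $d=h$ to
\[
P(u)=\sum_{a\in\Z_q^h}F(a)\prod_{i=1}^hu_{i,a_i}.\qedhere
\]
\end{proof}

\section{Lower Bounds for Undirected Graphs}\label{sec:undirected}

In this section $q=2$, and all edges have unit capacity. Two terminals $s$ and $t$ are always placed on sides $1$ and $0$, respectively.

\subsection{From Programs to Cuts}

A \emph{switch between $u$ and $v$ controlled by $(p,\bar p)$} consists of two new vertices $w,w'$ and eight edges. The vertex $w$ is joined to $u,v,p,t$, and $w'$ is joined to $u,v,\bar p,s$.

\begin{lemma}\label{lem:switch}
Fix the sides of $u,v,p,\bar p$, with $\phi(\bar p)=1-\phi(p)$. The least contribution of the switch to the cut, over all placements of $w$ and $w'$, is
\[
2+2\,\phi(p)\,|\phi(u)-\phi(v)|.
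\]
\end{lemma}

\begin{proof}
If $j$ of the four edges at $w$ lead to side $1$, the best placement of $w$ costs $\min(j,4-j)$. The same holds for $w'$. Let $a=\phi(u)+\phi(v)\in\{0,1,2\}$.

If $\phi(p)=1$, then $j=a+1$ for both vertices. Each costs $2$ when $a=1$, and $1$ otherwise. The total is $2+2|\phi(u)-\phi(v)|$.

If $\phi(p)=0$, then $j=a$ for $w$ and $j=a+2$ for $w'$. The costs are $a$ and $2-a$, and their sum is $2$.
\end{proof}

\paragraph{Construction.}
Given a program computing $F$, define $G_F$ as follows.
\begin{itemize}[leftmargin=2em,itemsep=1pt]
\item The $2h+2$ terminals are $s$, $t$ and $p_{i,v}$, for $i\in[h]$ and $v\in\{0,1\}$.
\item There is a \emph{state vertex} $(j,z)$ for each $0\le j\le L$ and $z\in\Sigma$.
\item For each $j\in[L]$, $z\in\Sigma$ and $v\in\{0,1\}$, there is a switch between $(j-1,z)$ and $(j,\pi_{j,v}(z))$, controlled by $(p_{i_j,v},\,p_{i_j,1-v})$.
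\item The vertices $(0,z)$ and $(L,z)$ are identified with $s$ if $\lab(z)=1$, and with $t$ otherwise.
\end{itemize}
The graph has $2L|\Sigma|$ switches and $16L|\Sigma|$ edges. Every non-terminal has degree at most eight. For an input $x$, let $X_x=\{s\}\cup\{p_{i,x_i}:i\in[h]\}$.

\begin{lemma}\label{lem:value}
For every $x$, we have $\mc_{G_F}(X_x)=|\Sigma|\,(4L+2F(x))$. Thus programs with common $L$ and $\Sigma$ for all $F$ give a $\frac1{2L}$-hard family on $\{0,1\}^h$.
\end{lemma}

\begin{proof}
Call the switch $(j,z,v)$ \emph{active} if $v=x_{i_j}$. Different switches have disjoint internal vertices, so we may optimize these separately. By Lemma~\ref{lem:switch}, the resulting cut value is $4L|\Sigma|$ plus twice the number of active switches whose two ends lie on different sides.

Each $\pi_{j,x_{i_j}}$ is a permutation. Before the identifications, the active switches therefore form $|\Sigma|$ vertex-disjoint paths, one from each $(0,z)$ to $(L,\Pi_x(z))$. The ends of this path are fixed on sides $\lab(z)$ and $\lab(z)+F(x)$, with addition in $\F_2$. Its interior vertices are free.

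If $F(x)=0$, each path can be placed entirely on one side. If $F(x)=1$, each path must change sides at least once, and once suffices. The paths are optimized independently, which gives the formula.
\end{proof}

\subsection{Sketches and Sparsifiers}

\begin{theorem}\label{thm:main}
Let $0<\eps<1/4$ and $k\ge1/\eps$. Any $(1+\eps)$-sketch for undirected unit-capacity graphs with $k$ terminals needs $\Omega(\eps k\,2^{1/(4\eps)})$ bits.
\end{theorem}

\begin{proof}
Let $h=\lceil1/(4\eps)\rceil-1\ge1$. Lemmas~\ref{lem:short} and~\ref{lem:value} give a $\frac1{4h}$-hard family on $\{0,1\}^h$. Here $\eps<\frac1{4h}$, and there are $2h+2\le1/\eps$ terminals.

Take the disjoint union of $r=\lfloor k/(2h+2)\rfloor\ge\eps k/2$ such graphs, with independently chosen functions, and add isolated terminals to reach $k$. To query one component, place all terminals outside it on side $0$. The other components then contribute nothing. This is a $\frac1{4h}$-hard family on $[r]\times\{0,1\}^h$, so Lemma~\ref{lem:hard}(a) gives $\Omega(r2^h)$ bits.
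\end{proof}

\begin{theorem}\label{thm:sparsifier}
For every $0<\eps\le1/8$, there is an undirected graph with at most $1/\eps$ terminals for which every $(1+\eps)$ cut sparsifier, and every $(1+\eps)$ flow sparsifier, has $\Omega(\eps\,2^{1/(8\eps)})$ edges. Consequently, it has $2^{\Omega(1/\eps)}$ vertices.
\end{theorem}

\begin{proof}
Use the family from Lemmas~\ref{lem:short} and~\ref{lem:value} with $h=\lfloor1/(8\eps)\rfloor$. Then $\delta=\frac1{4h}\ge2\eps$ and $2h+2\le1/\eps$. Lemma~\ref{lem:hard}(b) shows that some member needs $M=\Omega(2^h/h)$ edges. Parallel edges of a sparsifier can be merged, so this member also needs $\Omega(\sqrt M)$ vertices.
\end{proof}

The construction above spends two terminals on each input bit. At a slightly smaller error, one is enough.

\begin{theorem}\label{thm:table}
For even $k\ge4$, any $(1+1/k^2)$-sketch for undirected graphs with $k$ terminals needs $\Omega(2^k/\sqrt k)$ bits.
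\end{theorem}

\begin{proof}
Let $h=k-2$, and let $I$ be the set of inputs with exactly $h/2$ ones. Extend each $F:I\to\{0,1\}$ by zero, and build $G_F$ from Lemma~\ref{lem:short}. Remove the terminals $p_{i,0}$, and replace every edge $wp_{i,0}$ by the edges $wp_{l,1}$ for all $l\ne i$. There are now $k$ terminals.

Let $x\in I$. On either side, $w$ is separated from exactly $h/2$ of the terminals $p_{1,1},\dots,p_{h,1}$. It is separated from $p_{i,1}$ exactly when the old edge $wp_{i,0}$ would not have been cut. The new edges therefore cost exactly $h/2-1$ more than the edge they replace.

Each switch had one such edge. Since $L=2h$, the minimum cut becomes
\[
|\Sigma|\,(4L+2F(x))+2L|\Sigma|\,(h/2-1)=2|\Sigma|\,\bigl(h(h+2)+F(x)\bigr).
\]
The family is $\delta$-hard on $I$ with $\delta=1/(k(k-2))>1/k^2$. Finally, $|I|=\binom h{h/2}=\Omega(2^k/\sqrt k)$, and Lemma~\ref{lem:hard}(a) applies.
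\end{proof}

\subsection{Graphs That Can Hardly Be Compressed}

\begin{theorem}\label{thm:small}
For every $\gamma>0$ there is a constant $a$ such that the following holds for infinitely many $n$. There are undirected unit-capacity graphs with $n$ vertices, $O(n)$ edges and $O(\log n)$ terminals for which, at $\eps=\log^{-a}n$, sketches need $n^{1-\gamma}$ bits and cut sparsifiers need $n^{1-\gamma}$ edges.
\end{theorem}

\begin{proof}
Fix an integer $c>1/\gamma$, and apply Lemma~\ref{lem:value} to the programs of Corollary~\ref{cor:small}(a). The graphs have $n=\Theta(L|\Sigma|)$ vertices and $O(n)$ edges, where
\[
2^h\le n\le2^{(1+1/c)h}\poly(h).
\]
They have $2h+2=O(\log n)$ terminals, and $\delta=\frac1{2L}\ge\frac1{4h^{c+2}}$. With $a=c+3$, we have $\eps\le\delta/2$ for large $n$.

By Lemma~\ref{lem:hard}, sketches need $\Omega(2^h)$ bits and sparsifiers need $\Omega(2^h/h)$ edges. Both quantities are at least $n^{c/(c+1)}/\mathrm{polylog}(n)$. This exceeds $n^{1-\gamma}$ for large $n$.
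\end{proof}

\section{Lower Bounds for Directed Graphs}\label{sec:directed}

An undirected switch pays its overhead whether or not it is active, so a layer reading a $q$-valued variable would pay in proportion to $q$. Directed switches avoid this.

A \emph{directed switch from $u$ to $v$ controlled by $(a,b)$} has two new vertices $w,w'$ and five unit-capacity arcs:
\[
(u,w),\quad(w',w),\quad(w',v),\quad(a,w'),\quad(w,b).
\]
It is \emph{active} if $(\phi(a),\phi(b))=(1,0)$, and \emph{inactive} if $(\phi(a),\phi(b))=(0,1)$.

\begin{lemma}\label{lem:dswitch}
After optimizing over $w$ and $w'$, an inactive switch contributes $0$, and an active switch contributes $1+\phi(u)(1-\phi(v))$.
\end{lemma}

\begin{proof}
In the inactive case, setting $\phi(w)=1$ and $\phi(w')=0$ cuts no arc. In the active case the four placements have the following costs:
\[
\begin{array}{c|cccc}
(\phi(w),\phi(w'))&(0,0)&(1,1)&(0,1)&(1,0)\\\hline
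\text{cost}&1+\phi(u)&2-\phi(v)&2+\phi(u)-\phi(v)&2
\end{array}
\]
The minimum is $2$ if $(\phi(u),\phi(v))=(1,0)$, and $1$ otherwise.
\end{proof}

\paragraph{Construction.}
Given a program over $\Z_q$, take the same state vertices and identifications as before. The $2qh+2$ terminals are $s$, $t$ and $a_{i,v},b_{i,v}$, for $i\in[h]$ and $v\in\Z_q$. For each $j,z,v$, add a directed switch from $(j-1,z)$ to $(j,\pi_{j,v}(z))$, controlled by $(a_{i_j,v},b_{i_j,v})$. Call this graph $\vec G_F$, and let
\[
X_x=\{s\}\cup\{a_{i,x_i}:i\in[h]\}\cup\{b_{i,v}:i\in[h],\ v\ne x_i\}.
\]

\begin{lemma}\label{lem:dvalue}
For every $x$, we have $\mc_{\vec G_F}(X_x)=|\Sigma|\,(L+F(x)/2)$. Thus programs with common $L$ and $\Sigma$ for all $F$ give a $\frac1{2L}$-hard family on $\Z_q^h$.
\end{lemma}

\begin{proof}
Exactly the $L|\Sigma|$ switches with $v=x_{i_j}$ are active, and the rest are inactive. By Lemma~\ref{lem:dswitch}, the active switches contribute $L|\Sigma|$ and otherwise act as unit arcs. These arcs form $|\Sigma|$ internally disjoint paths, from $(0,z)$ to $(L,\Pi_x(z))$. An optimal cut pays $1$ for each path that starts on side $1$ and ends on side $0$, and nothing for the others.

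If $F(x)=0$, there is no such path. If $F(x)=1$, then $\Pi_x$ is a permutation that flips every label. Exactly half of the states then have label $1$, so there are $|\Sigma|/2$ such paths.
\end{proof}

\begin{theorem}\label{thm:directed}
Let $0<\eps<1/4$ and $k\ge2/\eps$. Any $(1+\eps)$-sketch for directed unit-capacity graphs with $k$ terminals needs $\Omega\bigl((\eps k)^{1/(4\eps)-1}\bigr)$ bits.
\end{theorem}

\begin{proof}
Let $h=\lceil1/(4\eps)\rceil-1$ and $q=\lfloor(k-2)/(2h)\rfloor$. Since $k>8$ and $\eps k\ge2$,
\[
\frac{k-2}{2h}>2\eps(k-2)\ge\tfrac32\eps k\ge\eps k+1.
\]
Hence $q\ge\eps k\ge2$. Lemmas~\ref{lem:short} and~\ref{lem:dvalue} give a $\frac1{4h}$-hard family on $\Z_q^h$ with at most $k$ terminals. As $\eps<\frac1{4h}$, Lemma~\ref{lem:hard}(a) gives $\Omega(q^h)$ bits.
\end{proof}

\section{Subset Sensitivity Oracles with Capacities}\label{sec:oracles}

We now return to the model of~\cite{CKS26}. The source $s$, the sink $t$ and the $\sigma$ susceptible edges are fixed during preprocessing. A query inserts or deletes at most $f$ susceptible edges. With probability at least $2/3$, the oracle must report the new $(s,t)$-max-flow value within a factor $1+\eps$.

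\begin{theorem}\label{thm:oracle}
The following bounds hold even if all non-susceptible edges have unit capacity. In (a) and (b), $f\ge2$ is even and $\sigma\ge2f$.
\begin{enumerate}[label=(\alph*)]
\item For undirected graphs and $\eps<1/(2f)$, the oracle needs $\Omega(2^{f/2})$ bits. This holds with only deletions, and also with only insertions.
\item For directed graphs and $\eps<1/(2f)$, the oracle needs $\Omega(\lfloor\sigma/f\rfloor^{f/2})$ bits, even with only insertions. If $\eps<1/(f(f+2))$, this holds on $n$-vertex graphs with $\log n=O(\sigma\log f)$.
\item For every $\gamma>0$ and infinitely many $n$, the oracle needs $n^{1-\gamma}$ bits on undirected $n$-vertex graphs, with $\sigma=O(\log n)$ and $\eps=1/\mathrm{polylog}(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We show that the queries recover the values $\mc(X_x)$. The proof of Lemma~\ref{lem:hard}(a) then applies unchanged. Each susceptible edge receives a capacity larger than the total capacity of the unit edges. Any unused susceptible edges are placed in a separate component.

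(a) Let $h=f/2$, and build $G_F$ from Lemma~\ref{lem:short}. For each of the $2h$ terminals $p=p_{i,v}$, add susceptible edges $sp$ and $pt$. For input $x$, keep $sp$ if $p\in X_x$, and keep $pt$ otherwise. This takes $f$ deletions if all susceptible edges are initially present, or $f$ insertions if none is. A minimum $(s,t)$-cut crosses no susceptible edge, so its value is $\mc_{G_F}(X_x)$. The gap is $\delta=\frac1{4h}=\frac1{2f}$.

(b) Let $h=f/2$ and $q=\lfloor\sigma/f\rfloor\ge2$. In $\vec G_F$, the $2qh\le\sigma$ susceptible arcs are $(s,a_{i,v})$ and $(b_{i,v},t)$, all initially absent. For input $x$, insert the $f$ arcs with $v=x_i$. This forces $a_{i,x_i}$ to side $1$ and $b_{i,x_i}$ to side $0$.

For $v\ne x_i$, the vertex $a_{i,v}$ has no incoming arcs, so moving it to side $0$ never increases a cut. Likewise, $b_{i,v}$ has no outgoing arcs and may be placed on side $1$. Thus the max-flow value is $\mc_{\vec G_F}(X_x)$.

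Lemma~\ref{lem:short} gives $\delta=\frac1{2f}$. Corollary~\ref{cor:small}(b) gives $\delta=\frac1{f(f+2)}$, with $O(qL|\Sigma|+\sigma)=2^{O(\sigma\log f)}$ vertices.

(c) Apply the reduction from (a) to the graphs of Theorem~\ref{thm:small}.
\end{proof}

There are at most $(e\sigma/f)^f$ queries, and one may simply store all their answers. Part (b) shows that approximation cannot reduce the exponent $f$ below $f/2$, when $\sigma$ is large compared with $f$.

\section{A Nearly Matching Upper Bound for Additive Error}\label{sec:upper}

Let $C$ be the total capacity of $G$. An \emph{additive $\eps$-sketch} estimates each $\mc_G(X)$ within $\pm\eps C$. The sketch may store the number $C$ itself at no charge.

\begin{theorem}\label{thm:upper}
Let $0<\eps\le1/2$ and $k\ge2$. Every directed or undirected graph with $k$ terminals has an additive $\eps$-sketch of
\[
k\log k\cdot(1/\eps)^{O(1/\eps)}
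\]
bits, which is correct for all $X\subseteq T$ simultaneously with probability at least $2/3$. For sufficiently small $\eps$ and $k\ge1/\eps$, additive $\eps$-sketches need $2^{\Omega(1/\eps)}$ bits.
\end{theorem}

\begin{proof}
\emph{Lower bound.} With the program of Lemma~\ref{lem:short}, the graph $G_F$ has $C=16L|\Sigma|$. The two possible values of $\mc_{G_F}(X_x)$ differ by $2|\Sigma|=C/(16h)$. Choose the largest $h$ with $\eps<1/(32h)$. An additive $\eps$-sketch then recovers each $F(x)$, so it needs $\Omega(2^h)$ bits as in Lemma~\ref{lem:hard}(a).

\medskip\noindent\emph{A smooth relaxation.}
For the upper bound it suffices to obtain error $O(\eps)C$. Replace each undirected edge by two opposite arcs, discard loops and zero-capacity arcs, and scale so that $C=1$. Let $d_v$ be the total capacity of the arcs incident to $v$, so $\sum_vd_v=2$. Discard non-terminals with $d_v=0$.

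Fix $X$. Let $K$ consist of all $\phi\in[0,1]^V$ that equal $1$ on $X$ and $0$ on $T\setminus X$. Define
\[
\Phi(\phi)=\sum_{(u,v)}c(u,v)\max(\phi_u-\phi_v,0).
\]
This is the average, over $\theta\in[0,1)$, of the value of the cut with source side $\{v:\phi_v>\theta\}$. Therefore $\min_K\Phi=\mc_G(X)$.

Let $\rho(\xi)$ equal $0$ for $\xi\le0$, equal $\xi^2/(2\eps)$ for $0\le\xi\le\eps$, and equal $\xi-\eps/2$ for $\xi\ge\eps$. Its derivative takes values in $[0,1]$ and is $(1/\eps)$-Lipschitz. The convex function $\Psi(\phi)=\sum_{(u,v)}c(u,v)\rho(\phi_u-\phi_v)$ satisfies
\[
\Psi\le\Phi\le\Psi+\eps/2.
\]
Regard the non-terminal coordinates as variables, with norm $\|\psi\|^2=\sum_{v\notin T}d_v\psi_v^2$. Then $K$ has diameter at most $\sqrt2$. For $\psi$ vanishing on $T$, we have
\[
\sum_{(u,v)}c(u,v)(\psi_u-\psi_v)^2\le2\|\psi\|^2,
\]
so $\Psi$ has $(2/\eps)$-Lipschitz gradient in this norm.

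\medskip\noindent\emph{A local algorithm.}
In this inner product, coordinate $v$ of $\nabla\Psi(\phi)$ is an expectation. Choose an arc $e$ incident to $v$ with probability $c(e)/d_v$. Take $\rho'(\phi_v-\phi_u)$ if $e=(v,u)$, and $-\rho'(\phi_u-\phi_v)$ if $e=(u,v)$. Averaging $R$ independent samples at each vertex gives an unbiased gradient estimate. Its mean squared error is at most $\sum_vd_v/R\le2/R$.

Run $R$ rounds of Lemma~\ref{lem:lan}, with fresh samples in each round and all variables initially $1/2$. The expected gap is $O(1/(\eps R^2)+1/R)$. For a suitable $R=O(1/\eps)$, the output $\phi^X\in K$ satisfies
\begin{equation}\label{eq:bias}
\mc_G(X)\le\mathbb E\,\Phi(\phi^X)\le\mc_G(X)+\eps.
\end{equation}

\medskip\noindent\emph{The sketch.}
The sampled arcs and the step sizes do not depend on $X$. Projection onto $K$ acts separately on each coordinate. Hence the two numbers held by a vertex after a round depend only on the previous numbers at that vertex and at its $R$ sampled neighbors.

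Unrolling this dependence expresses $\phi^X_v$ through a tree of depth at most $R$ in which each node has at most $R+1$ children. To evaluate the tree for any $X$, we need only its shape, the directions of the sampled arcs, and the names of the terminals at its leaves. These take $O((R+1)^R\log k)$ bits.

A \emph{sample} consists of an arc $(u,v)$ drawn with probability $c(u,v)$, together with the trees of $u$ and $v$ from one independent run of the algorithm. It determines
\[
Y(X)=\max(\phi^X_u-\phi^X_v,0)\in[0,1]
\]
for every $X$, and $\mathbb E\,Y(X)=\mathbb E\,\Phi(\phi^X)$. Store $O(k/\eps^2)$ independent samples, and answer a query by their average. By Hoeffding's inequality and a union bound over the $2^k$ sets $X$, with probability at least $2/3$ every average is within $\eps$ of its expectation. By~\eqref{eq:bias}, every answer is then within $2\eps$ of $\mc_G(X)$.
\end{proof}

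In particular, all queries with $\mc_G(X)\ge C/4$ can be answered within a factor $1+\eps$ using $k\log k\cdot(1/\eps)^{O(1/\eps)}$ bits. The queries of Lemma~\ref{lem:value} are of this kind. Any substantially stronger lower bound must therefore use cuts that form a small fraction of the total capacity, as the queries of Section~\ref{sec:directed} do when $q$ is large.

\end{document}
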